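\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}
\renewcommand{\div}{\operatorname{div}}

\title{The Vlasov-Poisson system with finite mass:\\ global flows and global existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Global weak solutions of the Vlasov-Poisson system are known to exist under conditions on the energy or on the moments of the initial datum. When only the mass is finite, Ambrosio, Colombo, and Figalli obtained generalized solutions, whose field may be generated in part by particles that have reached infinite velocity. We prove a scale-invariant dispersive estimate for trajectories in a time-dependent Coulomb field. Using it we show, in dimensions two and three and for both signs of the interaction: (1) that every renormalized solution is transported by a globally defined incompressible flow; (2) that every nonnegative $L^1$ datum generates a global solution of the unmodified system, and that solutions are strongly compact with respect to the datum. In the attractive case both results fail in every dimension $d\geq4$.
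\end{abstract}

\tableofcontents

\section{Introduction}

We consider the Cauchy problem for the Vlasov-Poisson system in dimension $d\geq 2$:
\begin{equation}\label{VP}
\begin{cases}
\partial_tf_t+v\cdot\nabla_xf_t+E_t\cdot\nabla_vf_t=0&\text{in }(0,\infty)\times\R^d\times\R^d\\[2pt]
\rho_t(x)=\int_{\R^d}f_t(x,v)\,dv&\text{in }(0,\infty)\times\R^d\\[2pt]
E_t=\sigma\,K*\rho_t&\text{in }(0,\infty)\times\R^d.
\end{cases}
\end{equation}
The unknown $f_t\geq0$ is a density of particles in phase space, and $K(x)=c_d\,x/|x|^d$ is normalized by $\div K=\delta_0$. The sign $\sigma=1$ describes a plasma and $\sigma=-1$ a self-gravitating gas. The natural condition under which $\rho_t$ and $E_t$ make sense is that the mass $\|f_t\|_{L^1}$ be finite.

\smallskip

Smooth compactly supported data generate global classical solutions when $d=2$ (Ukai and Okabe \cite{UO}, Horst \cite{Ho}) and when $d=3$ (Pfaffelmoser \cite{Pf}, Lions and Perthame \cite{LP}, Schaeffer \cite{Sc}). For $d\geq4$ they can blow up in the attractive case \cite{Ho}, while the repulsive case in dimension $4$ is treated in a recent preprint of Katriadakis \cite{Ka}.

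The theory of weak solutions rests on the energy. Arsen'ev \cite{Ar} considered bounded data, Horst and Hunze \cite{HH} data in $L^p$, and DiPerna and Lions \cite{DL} renormalized solutions with data in $L\log L$. For $\sigma=1$, data in $L^1$ with finite energy were reached by Bohun, Bouchut, and Crippa \cite{BBC} and by Ambrosio, Colombo, and Figalli \cite{ACF}. For $\sigma=-1$ and $d=3$ the energy controls the velocities only under a further assumption, such as the condition $f_0\in L^{9/7}$ in \cite{ACF}. Solutions of infinite energy were built in \cite{Pe,Ca,ZW,CZ}, where other moment or decay conditions are combined with higher integrability. Two questions on bounded solutions of finite energy in $\R^3$ were answered very recently: such solutions conserve the energy (Wang \cite{Wa}), but they need not be unique (Huang, Wu, and Xiong \cite{HWX}).

\smallskip

To our knowledge, the best result for a datum of finite mass only is still that of \cite{ACF}. There it is proved that renormalized solutions follow the trajectories of $(v,E_t)$, but these trajectories may reach infinity in finite time. This is excluded when $d\leq4$ and the kinetic and potential energies are integrable in time \cite[Corollary 2.3]{ACF}. Accordingly, the existence theorem for $L^1$ data \cite[Theorem 2.6]{ACF} concerns a relaxed system, in which the field is generated by an effective density $\rho^{\rm eff}_t\geq\rho_t$ that keeps track of the particles with infinite velocity.

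The purpose of this paper is to remove both the energy assumption and the effective density when $d\leq3$. The main case is $d=3$, which is critical in the following sense. A point mass $M$ substantially deflects the particles of speed $R$ that pass within distance $M/R^2$ of it. The phase volume of such particles per unit time is of order $R^3\cdot R\cdot(M/R^2)^2=M^2$, independently of $R$. Hence we need estimates without any loss in $R$, even a logarithmic one. We use two tools:\\
(i) a dispersive estimate with this scaling, valid in the field of an arbitrary time-dependent finite measure (Section \ref{sec:disp});\\
(ii) a gain over this scaling for self-consistent fields, which is uniform on compact sets of data in $L^1$ (Section \ref{sec:unif}).

The first tool is the main novelty. It comes from counting how often a particle can visit a moving ball, in a way reminiscent of Bourgain's bush argument \cite{Bo}. The second combines the first with the straight-line argument of Pfaffelmoser and Schaeffer, and with Serre's compensated integrability \cite{Se}, applied as in \cite{Wa}.

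The results are stated in Section \ref{sec:res}. In Section \ref{sec:VP} we deduce them from (i) and (ii), whose proofs occupy the last two sections.

\section{Statement of the results}\label{sec:res}

We write $z=(x,v)$ and $b_t(z)=(v,E_t(x))$. We denote by $\Leb$ the Lebesgue measure, by $|A|$ the measure of a set, by $B_r$ closed balls, and by $L^1_+$ the nonnegative integrable functions. Our notion of solution is the one in \cite{ACF}.

\begin{definition}\label{def:sol}
A function $f\in L^\infty((0,T);L^1_+(\R^{2d}))$ is a \emph{solution} of \eqref{VP} on $[0,T]$ with datum $f_0$ if $t\mapsto f_t$ is continuous on $[0,T]$ in duality with $C_c(\R^{2d})$, and
\begin{equation}\label{ren}
\int\varphi_0\,\beta(f_0)\,dz+\int_0^T\!\!\int(\partial_t\varphi_t+b_t\cdot\nabla\varphi_t)\,\beta(f_t)\,dz\,dt=0
\end{equation}
for all $\beta\in C^1\cap L^\infty(\R)$ and $\varphi\in C^1_c([0,T)\times\R^{2d})$.
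\end{definition}

The field $b$ has a unique Maximal Regular Flow, whose properties are recalled in Section \ref{sec:prel}. We denote by $Z_t(z)=Z(t,z)=(X(t,z),V(t,z))$ the flow starting at time $0$. We say that $f$ is \emph{transported by a global flow} if $Z(\cdot,z)$ is defined on all of $[0,T]$ for $f_0$-a.e.\ $z$ and $f_t=(Z_t)_\#f_0$ for every $t$.

Our first result is linear: no relation between $\rho$ and the flow is assumed.

\begin{theorem}\label{thm:flow}
Let $d=2,3$, $\sigma=\pm1$, and $\rho\in L^\infty((0,T);L^1_+(\R^d))$. Then, from any initial time $s\in[0,T]$, almost every trajectory of the Maximal Regular Flow of $(v,\sigma K*\rho_t)$ is defined on all of $[0,T]$. Up to null sets, each $Z_t$ is a bijection of $\R^{2d}$ preserving $\Leb$.
\end{theorem}

\begin{corollary}\label{cor:flow}
Let $d=2,3$ and $\sigma=\pm1$. Every solution of \eqref{VP} on $[0,T]$ is transported by a global flow, belongs to $C([0,T];L^1(\R^{2d}))$, and satisfies $f_t=f_0\circ Z_t^{-1}$. In particular $\int\psi(f_t)\,dz$ is constant in time for every Borel $\psi:[0,\infty)\to[0,\infty)$.
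\end{corollary}

Our second and main result is global existence for all data of finite mass, together with stability.

\begin{theorem}\label{thm:main}
Let $d=2,3$, $\sigma=\pm1$, and $f_0\in L^1_+(\R^{2d})$.
\begin{enumerate}
\item[(i)] There exists a solution $f\in C([0,\infty);L^1_+(\R^{2d}))$ of \eqref{VP} with datum $f_0$. It conserves the mass and is transported by a global incompressible flow.
\item[(ii)] Let $f^n$ be solutions on $[0,T]$ with $f^n_0\to f_0$ in $L^1$. Then a subsequence converges in $C([0,T];L^1(\R^{2d}))$ to a solution with datum $f_0$, and the corresponding flows converge locally in measure, uniformly in time.
\end{enumerate}
\end{theorem}

\begin{remark}
If $f_0$ is also bounded then so is $f$, and $f$ solves \eqref{VP} in the sense of distributions. Thus for $d\le3$ Arsen'ev's theorem holds without any moment condition. When $d=2$ no background density is needed.
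\end{remark}

By \cite{HWX}, for $d=3$ one cannot avoid passing to a subsequence in (ii). Nevertheless, compactness implies that nonuniqueness is exceptional.

\begin{corollary}\label{cor:gen}
Let $d=2,3$ and $\sigma=\pm1$. There is a dense $G_\delta$ subset of $L^1_+(\R^{2d})$ whose elements generate exactly one solution on every interval $[0,T]$.
\end{corollary}

Finally, in the attractive case the range of dimensions is optimal.

\begin{theorem}\label{thm:neg}
Let $d\geq4$ and $\sigma=-1$. There is a bounded, compactly supported $f_0\geq0$ such that no solution on $[0,1]$ with datum $f_0$ is transported by a global flow.
\end{theorem}

\begin{remark}
The same example shows that Theorem \ref{thm:flow} fails for $d\geq4$ and $\sigma=-1$. The case we do not settle is $d\geq4$ and $\sigma=1$. There, solutions exist for data of finite energy \cite[Corollary 2.7]{ACF}, and we do not know whether finite mass is enough.
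\end{remark}

\section{Vlasov-Poisson: global flows and global existence}\label{sec:VP}

\subsection{Maximal Regular Flows and a priori estimates}\label{sec:prel}

Let $\mu_t$, $t\in(0,T)$, be a measurable family of nonnegative measures on $\R^d$ with bounded mass, and let $b_t=(v,\sigma K*\mu_t)$. We use three facts from \cite{ACF}, which builds on \cite{ACF0}. The numbering is that of the arXiv version, and $e_t(\gamma):=\gamma(t)$.

\begin{itemize}
\item[(F1)] \cite[Theorems 4.3 and 4.4]{ACF} For each $s\in[0,T]$ there is a Maximal Regular Flow $Z(t,s,z)$, unique up to null sets. For a.e.\ $z$, the curve $Z(\cdot,s,z)$ is a locally absolutely continuous integral curve of $b$ passing through $z$ at time $s$. In each time direction, either it extends continuously to the endpoint of $[0,T]$, or it tends to infinity at the end of its interval of existence. The image under $Z(t,s,\cdot)$ of $\Leb$, restricted to the domain of this map, is at most $\Leb$. The semigroup property holds almost everywhere.
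\item[(F2)] \cite[Theorem 4.7]{ACF} Let $\eta$ be a finite measure on $C([0,T];\R^{2d})$, concentrated on integral curves of $b$, with $(e_t)_\#\eta\leq\Leb$ for all $t$. Then $\gamma=Z(\cdot,0,\gamma(0))$ for $\eta$-a.e.\ $\gamma$.
\item[(F3)] \cite[Theorems 2.2 and 5.1]{ACF} Let $f$ be a solution and $\mu_t=\rho_t$. There is a measure $\eta$ on $C([0,T];\R^{2d}\cup\{\infty\})$ such that $(e_t)_\#\eta=f_t\Leb$ on $\R^{2d}$ for all $t$. For each $s$, $\eta$-a.e.\ $\gamma$ with $\gamma(s)\neq\infty$ coincides with $Z(\cdot,s,\gamma(s))$ as long as the latter exists.
\end{itemize}
The times $0$ and $T$ play no special role in (F1), since $\mu_t$ can be extended by zero to a larger interval.

Our estimates use only the following properties of a flow.

\begin{definition}\label{def:adm}
Let $A\subset\R^{2d}$ have finite measure and let $M>0$. Consider a Borel family of curves $Z(\cdot,z)=(X(\cdot,z),V(\cdot,z))$, $z\in A$, each locally absolutely continuous on an interval $I(z)\subset[0,T]$ containing $0$. We call it \emph{admissible with mass $M$} if there are nonnegative measures $\mu_t$ with $\mu_t(\R^d)\leq M$ such that
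\begin{equation}\label{H1}
\dot X=V,\qquad|\dot V|\leq\int\frac{d\mu_t(y)}{|X-y|^{d-1}}\qquad\text{a.e.,}
\end{equation}
and, for all $t\in[0,T]$ and all Borel sets $D\subset\R^{2d}$,
\begin{equation}\label{H2}
|\{z\in A:Z(t,z)\in D\}|\leq|D|.
\end{equation}
Any condition on $Z(t,z)$ is understood to include the requirement $t\in I(z)$.
\end{definition}

For $d=2,3$ we have $c_d\leq1$, so the restriction of the flow in (F1) to $A$ is admissible. Given an admissible family in dimension $3$, let $n_R(t,\cdot)$ be the spatial density of the particles of speed at most $R$:
$$
\int_Dn_R(t,x)\,dx=|\{z\in A:X(t,z)\in D,\ |V(t,z)|\leq R\}|.
$$
By \eqref{H2}, $n_R\leq CR^3$, and clearly $\int n_R\,dx\leq|A|$. In particular
\begin{equation}\label{near}
\int_{B_a(y)}\frac{n_R(t,x)}{|x-y|^2}\,dx\leq CR^3a\qquad\text{for all }t,\ y,\ a.
\end{equation}
The complementary region is controlled by the next proposition, where
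$$
\I_{R,a}(t):=\sup_{y\in\R^3}\int_{|x-y|\geq a}\frac{n_R(t,x)}{|x-y|^2}\,dx,\qquad\Lambda:=|A|+M^2T.
$$

\begin{proposition}[Dispersive estimate]\label{prop:disp}
Let $d=3$. There is a universal constant $C$ such that, for every admissible family with mass $M$, every $R>0$, and every $\lambda\geq1$,
\begin{equation}\label{far}
\int_0^T\I_{R,\lambda M/R^2}(t)\,dt\leq C\lambda^{-1/10}\,\frac{\Lambda R}{M}.
\end{equation}
Consequently
\begin{equation}\label{all}
\int_0^T\I_{R,0}(t)\,dt\leq C\,\frac{\Lambda R}{M},\qquad\int_A\int_{I(z)}1_{\{|V|\leq R\}}|\dot V|\,dt\,dz\leq C\Lambda R.
\end{equation}
\end{proposition}

\begin{proposition}[Uniform bound on the velocities]\label{prop:unif}
Let $d=3$, let $f_0\in L^1_+(\R^6)$ with $\|f_0\|_{L^1}\leq M$, and let $Z:[0,T]\times\R^6\to\R^6$ be a Borel map with $Z(0,z)=z$. Assume that a.e.\ curve $Z(\cdot,z)$ is absolutely continuous, that $(Z_t)_\#\Leb\leq\Leb$, and that \eqref{H1} holds with $\mu_t=X(t,\cdot)_\#f_0$. Then, for $N,L\geq1$ and $R\geq\max\{32,2N\}$,
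$$
\Big|\Big\{z\in B_N:\sup_{[0,T]}|V(\cdot,z)|\geq R\Big\}\Big|\leq C_1\,\|(f_0-L1_{B_L})_+\|_{L^1}+C_2\,R^{-1/5},
$$
where $C_1=C_1(N,M,T)$ and $C_2=C_2(N,M,T,L)$.
\end{proposition}

In dimension $2$ both propositions are replaced by an elementary estimate.

\begin{lemma}\label{lem:2d}
Let $d=2$, and consider an admissible family with mass $M$ and $|V(0,\cdot)|\leq N$. Then for every integer $n\geq1$
$$
\Big|\Big\{z\in A:\sup_{I(z)}|V(\cdot,z)|> 2^nN\Big\}\Big|\leq CMT\sqrt{|A|/n}.
$$
\end{lemma}

\begin{proof}
Let $\Sigma_k=\{2^kN\leq|v|<2^{k+1}N\}$ and $m_k(t)=|\{z\in A:V(t,z)\in\Sigma_k\}|$. The particles with velocity in $\Sigma_k$ have spatial density at most $C(2^kN)^2$. Since $\||\cdot|^{-1}*h\|_\infty\leq C(\|h\|_1\|h\|_\infty)^{1/2}$ in the plane, \eqref{H1} gives
$$
\int_A\sum_{k=0}^{n-1}\frac{1_{\{V\in\Sigma_k\}}|\dot V|}{2^kN}\,dz\leq CM\sum_{k=0}^{n-1}m_k(t)^{1/2}\leq CM\sqrt{n|A|}.
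$$
Along a curve that crosses all $n$ shells, the time integral of the integrand on the left is at least $n$. Integrating in time proves the lemma.
\end{proof}

\subsection{Absence of blow-up: proof of Theorem \ref{thm:flow} and Corollary \ref{cor:flow}}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By translating and reversing time, it is enough to exclude blow-up forward in time from $s=0$. Let $A=B_N$, let $S\subset A$ be the set of points whose trajectory blows up, and let $M>0$ bound $\|\rho_t\|_{L^1}$. Since $\dot X=V$, the velocity is unbounded along these trajectories. If $d=2$, Lemma \ref{lem:2d} gives $|S|=0$.

If $d=3$ and $R\geq2N$, then
$$
\frac R2\,|S|\leq\int_A\int_{I(z)}1_{\{|V|\leq R\}}|\dot V|\,dt\,dz\leq\int_0^T\!\!\iint\frac{n_R(t,x)\,\rho_t(y)}{|x-y|^2}\,dx\,dy\,dt.
$$
Write $\rho_t=\min\{\rho_t,L\}+(\rho_t-L)_+$. The convolution of the first term with $|\cdot|^{-2}$ is at most $4\pi L+M$. For the second we use \eqref{near} with $a=\lambda M/R^2$, and \eqref{far}. This yields
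$$
|S|\leq\frac{2|A|T(4\pi L+M)}R+C\lambda M\int_0^T\|(\rho_t-L)_+\|_{L^1}\,dt+C\lambda^{-1/10}\Lambda.
$$
Letting first $R\to\infty$, then $L\to\infty$, and finally $\lambda\to\infty$, we get $|S|=0$.

By the semigroup property, $Z(t,0,\cdot)$ and $Z(0,t,\cdot)$ are inverse to each other a.e. Both push $\Leb$ to a measure not larger than $\Leb$, so both preserve it.
\end{proof}

\begin{lemma}\label{lem:strong}
Let $\Phi_n,\Phi$ be measure-preserving bijections of $\R^{2d}$, up to null sets, with $\Phi_n\to\Phi$ locally in measure. If $g_n\to g$ in $L^1_+$, then $g_n\circ\Phi_n^{-1}\to g\circ\Phi^{-1}$ in $L^1$.
\end{lemma}

\begin{proof}
Composition with these maps is an isometry of $L^1$, so we may assume $g_n=g=h\circ\Phi$ with $0\leq h\in C_c$. Then $\|g\circ\Phi_n^{-1}-h\|_{L^1}=\|h\circ\Phi-h\circ\Phi_n\|_{L^1}$. This tends to $0$ by Scheff\'e's lemma, because $h\circ\Phi_n\to h\circ\Phi$ locally in measure and all these functions have the same integral.
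\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Let $\eta$ be as in (F3). A curve which is not identically $\infty$ is finite at some rational time $s$. On $\R^{2d}$ we have $(e_s)_\#\eta\ll\Leb$, so by Theorem \ref{thm:flow} $\eta$-a.e.\ such curve is finite on all of $[0,T]$. By (F3) with $s=0$, it equals $Z(\cdot,\gamma(0))$. Hence $f_t=(Z_t)_\#f_0=f_0\circ Z_t^{-1}$, and continuity in $L^1$ follows from Lemma \ref{lem:strong}.
\end{proof}

\subsection{Stability and global existence: proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove (ii) in four steps, showing that the trajectories are tight and then identifying the limits of the fields, of the flows, and of the solutions. Existence follows in Step 5.

\step{Step 1: tightness of the trajectories.}
Let $Z^n$ be the flow of the field $b^n$ associated with $f^n$. By Corollary \ref{cor:flow} it is global and $f^n_t=(Z^n_t)_\#f^n_0$. Since $f^n_0$ converges in $L^1$,
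\begin{equation}\label{ui}
\lim_{L\to\infty}\sup_n\|(f^n_0-L1_{B_L})_+\|_{L^1}=0.
\end{equation}
Hence Proposition \ref{prop:unif} (Lemma \ref{lem:2d} if $d=2$) and $\dot X^n=V^n$ give, for every $N$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\sup_n\Big|\Big\{z\in B_N:\sup_{[0,T]}|Z^n(\cdot,z)|\geq R\Big\}\Big|=0.
\end{equation}
As $K\in L^{5/4}+L^\infty$, the fields $b^n$ are bounded in $L^{5/4}((0,T)\times B_R)$. By incompressibility,
$$
\sup_n\int_{\{\sup_t|Z^n|\leq R\}}\int_0^T|\dot Z^n|^{5/4}\,dt\,dz<\infty.
$$
By the Arzel\`a-Ascoli theorem, the images $\eta^n_N$ of $1_{B_N}\Leb$ under $z\mapsto Z^n(\cdot,z)$ are therefore tight in $C([0,T];\R^{2d})$. By \eqref{ui}, so are the images $\pi^n$ of $f^n_0\Leb$.

\step{Step 2: limit of the fields.}
Pass to a subsequence such that $\pi^n\to\pi$ narrowly, and let $\mu_t$ be the $x$-marginal of $(e_t)_\#\pi$. Then $\rho^n_t\to\mu_t$ narrowly for every $t$. The kernel $K$ is the sum of a bounded continuous kernel and one with arbitrarily small $L^1$ norm. Hence $b^n\to b:=(v,\sigma K*\mu_t)$ in $L^1((0,T)\times B_R)$ for every $R$. Let $Z$ be the Maximal Regular Flow of $b$.

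\step{Step 3: limit of the flows.}
Fix $N$ and let $\eta$ be a limit point of $\eta^n_N$. Then $(e_t)_\#\eta\leq\Leb$ and $(e_0)_\#\eta=1_{B_N}\Leb$. Let $O_R$ be the open set of curves with $\sup|\gamma|<R$, and let $c$ be a bounded continuous vector field. The function
$$
\gamma\mapsto1_{O_R}(\gamma)\,\Big|\gamma(t)-\gamma(0)-\int_0^tc_s(\gamma(s))\,ds\Big|
$$
is lower semicontinuous, and its integral against $\eta^n_N$ is at most $\|b^n-c\|_{L^1((0,T)\times B_R)}$. Therefore
$$
\int_{O_R}\Big|\gamma(t)-\gamma(0)-\int_0^tb_s(\gamma(s))\,ds\Big|\,d\eta\leq2\,\|b-c\|_{L^1((0,T)\times B_R)}.
$$
Since $c$, $R$, and $t$ are arbitrary, $\eta$ is concentrated on integral curves of $b$. By (F2), $Z(\cdot,z)$ is defined on $[0,T]$ for a.e.\ $z\in B_N$, and $\eta$ is the image of $1_{B_N}\Leb$ under $z\mapsto Z(\cdot,z)$. In particular the whole sequence $\eta^n_N$ converges to $\eta$.

Now test this convergence with $\min\{1,\|\gamma-G(\gamma(0))\|_\infty\}$, where the map $G:\R^{2d}\to C([0,T];\R^{2d})$ is continuous and close in measure on $B_N$ to $z\mapsto Z(\cdot,z)$. We obtain that $\sup_t|Z^n-Z|\to0$ in measure on $B_N$.

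\step{Step 4: limit of the solutions.}
By Step 3, $\pi$ is the image of $f_0\Leb$ under $z\mapsto Z(\cdot,z)$. Thus $\mu_t$ is the spatial marginal of $f_t:=(Z_t)_\#f_0$, which belongs to $L^1$ by (F1). So $b$ is the field generated by $f$, and Theorem \ref{thm:flow} gives $f_t=f_0\circ Z_t^{-1}$. Changing variables through $Z_t$ and applying the chain rule to $t\mapsto\varphi_t(Z(t,z))$ proves \eqref{ren}. By Lemma \ref{lem:strong}, $f$ is continuous in $L^1$ and $f^n_{t_n}\to f_t$ in $L^1$ whenever $t_n\to t$. This proves (ii).

\step{Step 5: existence.}
Choose nonnegative $f^n_0\in C^\infty_c$ converging to $f_0$ in $L^1$. They generate global classical solutions for both signs of $\sigma$ (see \cite{UO,Ho} for $d=2$ and \cite{Pf,Sc} for $d=3$). Then (i) follows from (ii), a diagonal argument in $T$, and Corollary \ref{cor:flow}.
\end{proof}

\begin{remark}
The approximation used in \cite[Theorem 2.6]{ACF} replaces $K$ by a mollification $K*\psi_n$. Since $|K*\psi_n|\leq C|x|^{1-d}$ uniformly in $n$, Proposition \ref{prop:unif} and Lemma \ref{lem:2d} apply to it, with $Cf^n_0$ in place of $f_0$. So \eqref{tight} holds, and for $d=2,3$ the generalized solutions built there satisfy $\rho^{\rm eff}=\rho$.
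\end{remark}

\subsection{Uniqueness and collapse: proof of Corollary \ref{cor:gen} and Theorem \ref{thm:neg}}

We need a weak-strong uniqueness lemma, valid in any dimension. It is a variant of the Lagrangian estimates of Loeper \cite{Lo} and Miot \cite{Mi}, in which only one solution has bounded density.

\begin{lemma}\label{lem:ws}
Let $f$ and $\tilde f$ be solutions on $[0,T]$ with the same bounded datum, transported by global flows $Z$ and $\tilde Z$. If all the $f_t$ vanish outside a fixed ball $B_R$, then $Z=\tilde Z$ $f_0$-a.e., and $f=\tilde f$.
\end{lemma}

\begin{proof}
Let $\omega(s)=s\log(e/s)$, which is concave and increasing on $[0,1]$. We use the standard bound
\begin{equation}\label{loglip}
\int_{B_{R+1}}|K(x-a)-K(x-a')|\,dx\leq C\,\omega(\min\{1,|a-a'|\}).
\end{equation}
As $\rho$ is bounded and supported in $B_R$, it shows that $E_t$ has modulus of continuity $C\omega$. Hence $D:=\min\{1,|Z-\tilde Z|\}$ satisfies
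$$
\partial_tD\leq C\omega(D)+1_{\{D<1\}}|E_t-\tilde E_t|(\tilde X).
$$
For $f_0$-a.e.\ point of $\{D<1\}$ we have $\tilde Z\in B_{R+1}$, and moreover $\tilde f\leq\|f_0\|_\infty$. So the integral of the last term against $f_0$ is at most $C\|E_t-\tilde E_t\|_{L^1(B_{R+1})}$. By \eqref{loglip} this is at most $C\int\omega(D)f_0\,dz$. By Jensen's inequality, the average $\delta(t)$ of $D$ with respect to $f_0$ satisfies $\delta'\leq C\omega(\delta)$ and $\delta(0)=0$. Osgood's lemma gives $\delta\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
We follow a classical category argument, used for the Euler equations in \cite{Li}. Let $\Delta_T(f_0)$ be the diameter in $C([0,T];L^1)$ of the set of solutions with datum $f_0$. By Theorem \ref{thm:main}(ii), $\Delta_T$ is upper semicontinuous on $L^1_+$. It vanishes at nonnegative data in $C^\infty_c$, by Corollary \ref{cor:flow} and Lemma \ref{lem:ws} applied with $f$ the classical solution. So $\bigcap_{k\geq1}\{\Delta_k<1/k\}$ is a dense $G_\delta$. Every solution on $[0,T]$ extends to all times by Theorem \ref{thm:main}(i), so this set has the required property.
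\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
By Lemma \ref{lem:ws} it suffices to find a solution on $[0,1)$ with the following two properties. On each $[0,t_1]$ with $t_1<1$, it is bounded, compactly supported, and transported by its flow, which is classical because the field is log-Lipschitz. On a set of positive mass, $|V(t,z)|\to\infty$ as $t\uparrow1$.

\step{Step 1: change of variables.}
Let $\phi(t)>0$ satisfy $\phi(0)=1$ and $\phi(t)\to0$ as $t\uparrow1$. Set $y=x/\phi$, $w=\phi v-\dot\phi x$, and $d\tau=dt/\phi^2$. The map $(x,v)\mapsto(y,w)$ preserves volume. If $\varrho$ is the spatial density in the variable $y$, and primes denote derivatives in $\tau$, the characteristic system becomes
\begin{equation}\label{resc}
y'=w,\qquad w'=-\phi^{4-d}\,K*\varrho\,(y)-\phi^3\ddot\phi\,y.
\end{equation}
When $\varrho$ is radial, the angular momentum $x\wedge v=y\wedge w$ is conserved, and it is nonzero a.e. If $y$ stays bounded then $x\to0$, and therefore $|v|\to\infty$. So we only need $y$ to stay bounded on a set of positive mass.

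\step{Step 2: the case $d=4$.}
This is the pseudo-conformal blow-up, see \cite{LMR}. With $\phi=1-t$, \eqref{resc} is again the characteristic system of \eqref{VP}, so any bounded, radial, compactly supported steady state will do. For instance, since the exponent $2$ is subcritical in $\R^4$, the equation $-\Delta U=2\pi^2U^2$ has a positive radial solution in the unit ball that vanishes on the boundary. Extend it to a $C^1$ radial function, harmonic and negative outside the ball. Then $1_{\{|w|^2<2U(y)\}}$ has density $\varrho=2\pi^2U_+^2$ and field $-K*\varrho=\nabla U$, so it is a steady state.

\step{Step 3: the case $d\geq5$.}
We build a solution with a homogeneous core, a device used in dimension $3$ by Rein and Taegert \cite{RT}. Let $\phi=(1-t)^{2/d}$. Then $\ddot\phi=-\kappa\phi^{1-d}$ with $\kappa=2(d-2)/d^2$, and $\tau$ ranges over $[0,\tau_*)$ with $\tau_*=d/(d-4)\leq5$. Put $\varrho_*=d\kappa$. For radial $\varrho$, let $\bar\varrho(\tau,r)$ be its average on $B_r$. Then \eqref{resc} reads
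\begin{equation}\label{resc2}
y''=a\,y,\qquad a=\phi^{4-d}\,\frac{\varrho_*-\bar\varrho(\tau,|y|)}d.
\end{equation}
Take the datum $g_0(y,w)=\varrho_*|B_{1/10}|^{-1}1_{B_2}(y)1_{B_{1/10}}(w)$, and let
$$
P(\tau)=3\exp\int_0^\tau(1+\kappa\phi^{4-d})\,d\tau'.
$$
Let $\mathcal K$ be the set of functions $\varrho(\tau,y)$, radial in $y$, such that for a.e.\ $\tau$
$$
0\leq\varrho\leq\|g_0\|_\infty|B_{P(\tau)}|\,1_{B_{P(\tau)}},\qquad\bar\varrho\leq\varrho_*,\qquad\varrho=\varrho_*\ \text{ on }B_{2-\tau/10}.
$$
This set is convex and contains $\varrho_*1_{B_2}$. It is compact and metrizable for weak$^*$ convergence in $L^\infty$ on compact time intervals. For $\varrho\in\mathcal K$, let $\mathcal T\varrho$ be the spatial density obtained by transporting $g_0$ along \eqref{resc2}. The forces are uniformly log-Lipschitz, locally in time, and depend weakly continuously on $\varrho$. Hence the trajectories, and with them $\mathcal T\varrho$, depend continuously on $\varrho$.

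We claim that $\mathcal T\varrho\in\mathcal K$. Since $0\leq a\leq\kappa\phi^{4-d}$, we have $|y|+|w|\leq P(\tau)$, which gives the first condition. For the other two we compare $y$ with the free motion $\bar y(\tau)=y_0+\tau w_0$:
\begin{itemize}
\item[(a)] If $|\bar y(\tau)|\leq2-\tau/10$, then $y=\bar y$ on $[0,\tau]$. Indeed $|\bar y(\tau')|\leq2-\tau'/10$ for $\tau'\leq\tau$, so $a$ vanishes along $\bar y$. This applies for all $\tau$ if $|y_0|\leq1$.
\item[(b)] We always have $|y(\tau)|\geq|\bar y(\tau)|$. By (a) we may assume $|y_0|>1$. Write $y=\alpha y_0+\beta w_0$, where $\alpha,\beta$ are the fundamental solutions of $u''=au$. Then $\alpha\geq1$ and $(\beta/\alpha)'=\alpha^{-2}\in(0,1]$. So $y/\alpha$ and $\bar y$ stay in $B_{1/2}(y_0)$, whence $y(\tau')\cdot\bar y(\tau)\geq0$ for all $\tau',\tau$. Multiplying the identity $y(\tau)=\bar y(\tau)+\int_0^\tau(\tau-\tau')\,a\,y(\tau')\,d\tau'$ by $\bar y(\tau)$ gives the inequality.
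\end{itemize}
The density of the free motion is at most $\varrho_*$, with equality on $B_{2-\tau/10}$. By (b), $\mathcal T\varrho$ has no more mass than the free density in any ball $B_r$. By (a) and (b), the two densities coincide on $B_{2-\tau/10}$. This proves the claim.

The Schauder-Tychonoff theorem provides a fixed point of $\mathcal T$, that is, a solution. By (a), $y$ stays bounded whenever $|y_0|\leq1$.
\end{proof}

\section{A dispersive estimate for trajectories in a Coulomb field}\label{sec:disp}

In this section $d=3$ and we prove Proposition \ref{prop:disp}. After rescaling we will have $M=R=1$, and we will have to bound the time that particles spend in a ball of radius $r\geq1$ whose center moves arbitrarily. The idea is that the particles which lie in the ball at a given time then disperse so efficiently that few of them can ever be found in it much later. The exponents below are not optimized.

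\begin{lemma}[Late returns are rare]\label{lem:bush}
Consider an admissible family with mass $1$. Let $r\geq1$, $t_0\in[0,T]$, $t_i=t_0+ir$, and let $y_0,y_1,\dots$ be arbitrary points of $\R^3$. Set
$$
S=\{z\in A:|X(t_0,z)-y_0|\leq r,\ |V(t_0,z)|\leq1\}.
$$
Then for every integer $N\geq1$
$$
\big|\{z\in S:|X(t_i,z)-y_i|\leq r\text{ for some }i\geq N\}\big|\leq Cr^3\big(r^{-9/8}+N^{-5/4}\big).
$$
\end{lemma}

\begin{proof}
By translation we may assume $t_0=0$ and $y_0=0$. By \eqref{H2}, $|S|\leq Cr^3$. For $k\geq0$ define
$$
s_k=2^kr,\qquad\theta_k=2^{-4k/5},\qquad\lambda_k=s_k\theta_k=2^{k/5}r,
$$
and set $J_0=[0,s_0]$ and $J_k=(s_{k-1},s_k]$ for $k\geq1$. Note that
\begin{equation}\label{lk}
\lambda_k^3=r^3\theta_k^{-3/4}.
\end{equation}
We allow the velocity to vary by $\theta_k$ during $J_k$. The particles that have respected this bound up to time $s$ form the set
$$
G_s=\Big\{z\in S:s\in I(z),\ \int_{J_k\cap[0,s]}|\dot V|\,dt\leq\theta_k\text{ for all }k\Big\}.
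$$
We first show that $G_s$ disperses. We then use this to show that few particles leave it.

\step{Step 1: dispersion of $G_s$.}
We claim that, for $s\in J_k$, $y\in\R^3$, and $\ell>0$,
\begin{equation}\label{morrey}
\big|\{z\in G_s:|X(s,z)-y|\leq\ell\}\big|\leq Cr^3(\ell/s_k)^{9/4}.
\end{equation}
Put $q=\ell/s_k$. We may assume $q<1$, since $|S|\leq Cr^3$. If $k=0$ then $|V(s)|\leq2$ on $G_s$, and \eqref{H2} bounds the measure by $C\ell^3=Cr^3q^3$.

Let $k\geq1$, so that $s\geq s_k/2$. Since $\frac d{dt}(X-tV)=-t\dot V$, summing geometric series gives, on $G_s$,
\begin{align}
|X(t)-tV(t)|&\leq r+\sum_{i\leq j}\lambda_i\leq C\lambda_j&&\text{for }t\leq\min\{s,s_j\},\label{Y}\\
|V(s)-V(s_j)|&\leq\sum_{i>j}\theta_i\leq C\theta_j&&\text{for }j<k.\label{dV}
\end{align}
For $z$ in the set in \eqref{morrey}, the bound \eqref{Y} with $t=s$ and $j=k$ yields
\begin{equation}\label{Vs}
|V(s)-y/s|\leq C(q+\theta_k).
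\end{equation}

If $q\leq\theta_k$, then $Z(s,z)\in B_\ell(y)\times B_{C\theta_k}(y/s)$. By \eqref{H2} and \eqref{lk}, the measure in \eqref{morrey} is at most
$$
C\ell^3\theta_k^3=Cq^3\lambda_k^3=Cr^3q^3\theta_k^{-3/4}\leq Cr^3q^{9/4}.
$$

If $\theta_k<q<1$, we go back to an earlier time. Choose $0\leq j<k$ with $\theta_{j+1}<q\leq\theta_j$, so that $\theta_j\leq2q$. By \eqref{Y}, \eqref{dV}, and \eqref{Vs},
$$
Z(s_j,z)\in\{(x,v):|v-y/s|\leq Cq,\ |x-s_jv|\leq C\lambda_j\}.
$$
This set has measure $Cq^3\lambda_j^3=Cr^3q^3\theta_j^{-3/4}\leq Cr^3q^{9/4}$. Applying \eqref{H2} at time $s_j$ completes the proof of \eqref{morrey}.

Since $9/4>2$, summing \eqref{morrey} over dyadic annuli gives
\begin{equation}\label{morrey2}
\int_{G_s}\frac{1_{\{|X(s,z)-y|\leq\ell\}}}{|X(s,z)-y|^2}\,dz\leq Cr^3s_k^{-9/4}\ell^{1/4}\qquad\text{for }s\in J_k.
\end{equation}

\step{Step 2: few particles leave $G_s$.}
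Let $D_k$ be the set of $z\in S$ for which $k$ is the first index with $\int_{J_k\cap I(z)}|\dot V|\,dt>\theta_k$. Such a particle belongs to $G_s$ until the variation of its velocity in $J_k$ reaches $\theta_k$. Thus
$$
\theta_k\leq\int_{J_k}1_{G_s}(z)\,|\dot V(s,z)|\,ds\qquad\text{for }z\in D_k.
$$
Split the integral in \eqref{H1} at distance $\ell_k=s_k(2/\lambda_k)^{1/2}$. The far part is at most $\ell_k^{-2}=\theta_k/(2s_k)$, so it contributes at most $\theta_k/2$ over $J_k$. We integrate the near part over $D_k$, using \eqref{morrey2} and $\mu_s(\R^3)\leq1$:
$$
\frac{\theta_k}2\,|D_k|\leq\int_{J_k\cap[0,T]}\int\!\!\int_{G_s}\frac{1_{\{|X-y|\leq\ell_k\}}}{|X-y|^2}\,dz\,d\mu_s(y)\,ds\leq Cr^3s_k^{-5/4}\ell_k^{1/4}\leq Cr^3s_k^{-1}\lambda_k^{-1/8}.
$$
Hence $|D_k|\leq Cr^3\lambda_k^{-9/8}$, and $\sum_k|D_k|\leq Cr^{3-9/8}$.

\step{Step 3: conclusion.}
If $z\in S\setminus\bigcup_kD_k$ and $|X(ir,z)-y_i|\leq r$, then $z\in G_{ir}$. By \eqref{morrey} with $\ell=r$, for each $i\geq1$ these points form a set of measure at most $Cr^3i^{-9/4}$. It remains to sum over $i\geq N$ and add the bound of Step 2.
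\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disp}]
We first treat a normalized case and then rescale.

\step{Step 1: the case $M=R=1$.}
For $r\geq1$ let $h_r(t)=\sup_y\int_{B_r(y)}n_1(t,x)\,dx$. We claim that
\begin{equation}\label{hr}
\int_0^Th_r(t)\,dt\leq Cr^{19/10}(|A|+T).
\end{equation}
Fix $t_0\in[0,r)$. For each $i\geq0$ with $t_i:=t_0+ir\leq T$, choose any point $y_i$ and set
$$
S_i=\{z\in A:|X(t_i,z)-y_i|\leq r,\ |V(t_i,z)|\leq1\}.
$$
Let $N=\lceil r^{9/10}\rceil$, and let $S_i'=S_i\cap\bigcup_{j\geq i+N}S_j$. Each $z$ belongs to at most $N$ of the sets $S_i\setminus S_i'$, because two such indices differ by less than $N$. At most $T/r$ of the sets $S_i'$ are nonempty. By Lemma \ref{lem:bush}, applied from time $t_i$, each of them has measure at most $Cr^{15/8}$. Therefore
$$
\sum_i|S_i|\leq N|A|+C\,\frac Tr\,r^{15/8}\leq Cr^{9/10}(|A|+T).
$$
Since the points $y_i$ are arbitrary, the same bound holds for $\sum_ih_r(t_0+ir)$. Integrating over $t_0\in[0,r)$ gives \eqref{hr}.

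Now $\I_{1,\lambda}\leq\sum_{j\geq0}(2^j\lambda)^{-2}h_{2^{j+1}\lambda}$. So \eqref{hr} implies
$$
\int_0^T\I_{1,\lambda}\,dt\leq C\lambda^{-1/10}(|A|+T),
$$
which is \eqref{far} in this case.

\step{Step 2: scaling.}
In general, let $\ell=M/R^2$ and set $x=\ell\tilde x$, $v=R\tilde v$, $t=(\ell/R)\tilde t$, rescaling the labels $z$ in the same way. The new family is admissible with mass $M/(\ell R^2)=1$, and $|\tilde A|+\tilde T=R^3\Lambda/M^3$. Moreover
$$
\int_0^T\I_{R,\lambda\ell}\,dt=\frac\ell R\,\frac{(\ell R)^3}{\ell^2}\int_0^{\tilde T}\tilde\I_{1,\lambda}\,d\tilde t=\frac{M^2}{R^2}\int_0^{\tilde T}\tilde\I_{1,\lambda}\,d\tilde t,
$$
so \eqref{far} follows from Step 1. Taking $\lambda=1$ and adding \eqref{near} with $a=\ell$, which contributes $CMRT\leq C\Lambda R/M$, we get the first inequality in \eqref{all}. The second follows from the first and \eqref{H1}.
\end{proof}

\section{Uniform bounds for self-consistent fields}\label{sec:unif}

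It remains to prove Proposition \ref{prop:unif}, so again $d=3$. By \eqref{all}, the phase volume that reaches speed $R$ is bounded independently of $R$, and we must show that it is small. Proposition \ref{prop:disp} takes care of the part of $f_0$ with small mass. We split the bounded part into slow and fast particles, and use one lemma for each.

For the slow particles we rely on Serre's inequality \cite[Theorem 2.3]{Se}. If $\mathbb A$ is a bounded integrable field of symmetric positive semidefinite $4\times4$ matrices on $\R^4$, and its row-wise divergence is a finite measure, then
\begin{equation}\label{serre}
\int_{\R^4}(\det\mathbb A)^{1/3}\leq C\,\big(|{\rm Div}\,\mathbb A|(\R^4)\big)^{4/3}.
\end{equation}
The result is stated in \cite{Se} on bounded convex domains, and \eqref{serre} follows by applying it to cutoffs of $\mathbb A$. The next lemma is a version, localized in velocity, of Wang's density estimate \cite{Wa}. The bound \eqref{all} takes the place of the energy.

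\begin{lemma}\label{lem:L2}
For an admissible family of curves that are absolutely continuous on all of $[0,T]$,
$$
\int_0^T\!\!\int n_R^2\,dx\,dt\leq C\Lambda^{4/3}R.
$$
\end{lemma}

\begin{proof}
Let $g_t\leq1$ be the density of $(Z_t)_\#(1_A\Leb)$. Fix $\chi\in C^\infty_c(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$, and write $U=(1,v/R)$. For $0<t<T$ set
$$
\mathbb A(Rt,x)=\int U\otimes U\,\chi(v/R)\,g_t(x,v)\,dv,
$$
and extend $\mathbb A$ by zero to $\R^4$. For $\varphi\in C^1_c(\R^4)$ we have
$$
\int_{\R^4}\mathbb A\nabla\varphi=\int_A\int_0^T\chi(V/R)\,(1,V/R)\,\frac d{dt}\big[\varphi(Rt,X)\big]\,dt\,dz.
$$
Integrating by parts in time and using \eqref{all}, we find
$$
|{\rm Div}\,\mathbb A|(\R^4)\leq C|A|+\frac CR\int_A\int_0^T1_{\{|V|\leq2R\}}|\dot V|\,dt\,dz\leq C\Lambda.
$$

Fix $(t,x)$ such that $m:=\int\chi(v/R)\,g_t\,dv>0$, and note that $m\geq n_R(t,x)$. Then $\det\mathbb A=m^4\det\Sigma$, where $\Sigma$ is the covariance matrix of $u=v/R$ under a probability whose density in $u$ is at most $R^3/m$. By Chebyshev's inequality, the ellipsoid $\{(u-\bar u)\cdot\Sigma^{-1}(u-\bar u)\leq6\}$ centered at the mean has probability at least $1/2$. Its volume is $C(\det\Sigma)^{1/2}$, so $\det\Sigma\geq c\,m^2/R^6$. Thus $(\det\mathbb A)^{1/3}\geq c\,n_R^2/R^2$. Since the volume element in \eqref{serre} is $R\,dt\,dx$, the lemma follows.
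\end{proof}

For the fast particles we use the straight-line argument of \cite{Pf,Sc}.

\begin{lemma}\label{lem:pair}
Let $(X,V)$ and $(X',V')$ be absolutely continuous curves on $[0,t_*]$ with $\dot X=V$, $\dot X'=V'$, and $|V|\leq W/4$. Then for every $a>0$
$$
\int_0^{t_*}\frac{1_{\{W\leq|V'|\leq2W\}}}{\max\{a,|X-X'|\}^2}\,dt\leq\frac8{aW}\Big(1+\frac4W\int_0^{t_*}1_{\{|V'|\leq3W\}}|\dot V'|\,dt\Big).
$$
\end{lemma}

\begin{proof}
We cover the closed set $\{t:W\leq|V'(t)|\leq2W\}$ by intervals $[t_i,t_i']$. Here $t_i$ is the first time in this set not earlier than $t_{i-1}'$, and $t_i'$ is the first later time at which $|V'-V'(t_i)|=W/4$, or $t_*$ if there is none. On these intervals $|V'|\leq3W$, and on each of them except the last, $\int|\dot V'|\,dt\geq W/4$. So their number is bounded by the expression in parentheses.

On $[t_i,t_i']$, the unit vector $e=V'(t_i)/|V'(t_i)|$ satisfies $\frac d{dt}(X'-X)\cdot e\geq W/2$. Hence each interval contributes at most $\frac2W\int_\R\max\{a,|u|\}^{-2}\,du=\frac8{aW}$.
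\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unif}]
The restrictions of $Z$ to $A=B_N$ and to $A'=B_L$ are admissible with mass $M$. Let $n_R$ and $n'_R$ be the corresponding densities. We write $(X,V)=Z(t,z)$ and $(X',V')=Z(t,z')$.

Let $t_R(z)$ be the first time at which $|V|=R$, or $T$ if there is none. Since $R\geq2N$, the measure we want to estimate is at most
\begin{equation}\label{start}
\frac2R\int_A\int_0^{t_R(z)}|\dot V|\,dt\,dz\leq\frac2R\int_A\int_0^{t_R(z)}\!\!\int\frac{f_0(z')}{|X-X'|^2}\,dz'\,dt\,dz.
\end{equation}
Set $h=(f_0-L1_{A'})_+$ and $W=R^{7/5}$, so that $W\geq4R$. Then
$$
f_0(z')\leq h(z')+L1_{A'}(z')1_{\{|V'|\leq W\}}+L1_{A'}(z')1_{\{|V'|>W\}}.
$$
Accordingly, the triple integral in \eqref{start} is at most $Q_1+Q_2+Q_3$.

\step{Step 1: the part of small mass.}
By \eqref{all},
$$
Q_1\leq\|h\|_{L^1}\int_0^T\I_{R,0}\,dt\leq C(N,M,T)\,\|h\|_{L^1}\,R.
$$
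In the remaining steps, constants may also depend on $L$.

\step{Step 2: slow particles.}
We use the Hardy-Littlewood-Sobolev inequality, the interpolation $\|n\|_{3/2}\leq\|n\|_1^{1/3}\|n\|_2^{2/3}$, H\"older's inequality in time, and Lemma \ref{lem:L2}:
\begin{align*}
Q_2&\leq C\int_0^T\|n_R\|_{3/2}\,\|n'_W\|_{3/2}\,dt\\
&\leq C\Big(\int_0^T\|n_R\|_2^2\,dt\Big)^{1/3}\Big(\int_0^T\|n'_W\|_2^2\,dt\Big)^{1/3}\leq C(RW)^{1/3}=CR^{4/5}.
\end{align*}

\step{Step 3: fast particles.}
Let $a=R^{-11/5}$. By \eqref{near}, the region $|X-X'|\leq a$ contributes at most $CR^3a$ to $Q_3$. In the region $|X-X'|>a$ we apply Lemma \ref{lem:pair} on $[0,t_R(z)]$, with $W_j=2^jW$ in place of $W$ for each $j\geq0$. By \eqref{all} applied to $A'$,
$$
\int_{A'}\frac1{W_j}\int_0^T1_{\{|V'|\leq3W_j\}}|\dot V'|\,dt\,dz'\leq C
$$
uniformly in $j$. Therefore
$$
Q_3\leq CR^3a+\sum_{j\geq0}\frac C{aW_j}\leq CR^{4/5}.
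$$
Inserting the three bounds in \eqref{start} concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF0} L. Ambrosio, M. Colombo, A. Figalli, Existence and uniqueness of maximal regular flows for non-smooth vector fields, \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{ACF} L. Ambrosio, M. Colombo, A. Figalli, On the Lagrangian structure of transport equations: the Vlasov-Poisson system, \emph{Duke Math. J.} 166 (2017); arXiv:1412.3608.

\bibitem{Ar} A. A. Arsen'ev, Existence in the large of a weak solution of Vlasov's system of equations, \emph{Zh. Vychisl. Mat. i Mat. Fiz.} 15 (1975).

\bibitem{BBC} A. Bohun, F. Bouchut, G. Crippa, Lagrangian solutions to the Vlasov-Poisson system with $L^1$ density, \emph{J. Differential Equations} 260 (2016).

\bibitem{Bo} J. Bourgain, Besicovitch type maximal operators and applications to Fourier analysis, \emph{Geom. Funct. Anal.} 1 (1991).

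\bibitem{Ca} F. Castella, Propagation of space moments in the Vlasov-Poisson equation and further results, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999).

\bibitem{CZ} Z. Chen, X. Zhang, Global existence to the Vlasov-Poisson system and propagation of moments without assumption of finite kinetic energy, \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{DL} R. J. DiPerna, P.-L. Lions, Solutions globales d'\'equations du type Vlasov-Poisson, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 307 (1988).

\bibitem{Ho} E. Horst, On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation, I and II, \emph{Math. Methods Appl. Sci.} 3 (1981) and 4 (1982).

\bibitem{HH} E. Horst, R. Hunze, Weak solutions of the initial value problem for the unmodified non-linear Vlasov equation, \emph{Math. Methods Appl. Sci.} 6 (1984).

\bibitem{HWX} F. Huang, J. Wu, H. Xiong, Sharp nonuniqueness for the three-dimensional Vlasov-Poisson system, arXiv:2612.09784.

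\bibitem{Ka} E. Katriadakis, Global well-posedness for the four-dimensional repulsive Vlasov-Poisson system and for Vlasov-Riesz equations, arXiv:2609.09512.

\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el, The orbital stability of the ground states and the singularity formation for the gravitational Vlasov Poisson system, \emph{Arch. Ration. Mech. Anal.} 189 (2008).

\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.

\bibitem{LP} P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, \emph{Invent. Math.} 105 (1991).

\bibitem{Lo} G. Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem{Mi} E. Miot, A uniqueness criterion for unbounded solutions to the Vlasov-Poisson system, \emph{Comm. Math. Phys.} 346 (2016).

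\bibitem{Pe} B. Perthame, Time decay, propagation of low moments and dispersive effects for kinetic equations, \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992).

\bibitem{RT} G. Rein, L. Taegert, Gravitational collapse and the Vlasov-Poisson system, \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem{Sc} J. Schaeffer, Global existence of smooth solutions to the Vlasov-Poisson system in three dimensions, \emph{Comm. Partial Differential Equations} 16 (1991).

\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018); arXiv:1705.00331.

\bibitem{UO} S. Ukai, T. Okabe, On classical solutions in the large in time of two-dimensional Vlasov's equation, \emph{Osaka J. Math.} 15 (1978).

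\bibitem{Wa} Z. Wang, A critical density estimate for the Vlasov-Poisson system: energy conservation and moment propagation, arXiv:2607.26840.

\bibitem{ZW} X. Zhang, J. Wei, The Vlasov-Poisson system with infinite kinetic energy and initial data in $L^p(\R^6)$, \emph{J. Math. Anal. Appl.} 341 (2008).

\end{thebibliography}

\end{document}
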